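\documentclass{amsart}
\usepackage{amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathcal{N}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}_1^+}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Kuroda's theorem for noncommuting $n$-tuples and hyperfiniteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\alpha$ be an $n$-tuple of bounded self-adjoint operators, not assumed to commute, and let $W^*(\alpha)$ be the von Neumann algebra it generates. Suppose $W^*(\alpha)$ is finite and not hyperfinite. We prove that $\alpha$ has a quasicentral approximate unit relative to a Banach ideal $\J$ if and only if $\J$ is not contained in the Macaev ideal. For algebras of arbitrary type, we prove that a finite quasicentral modulus relative to some Schatten class forces $W^*(\alpha)$ to be hyperfinite. We also construct a tuple whose Macaev modulus vanishes although $W^*(\alpha)$ is not hyperfinite. These results characterise hyperfiniteness in terms of perturbation theory.
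\end{abstract}
\maketitle

\section{Introduction}

Let $H$ be a separable Hilbert space. By a \emph{Banach ideal} we mean a symmetrically normed ideal in $B(H)$. Kuroda \cite{Ku} proved that a self-adjoint operator can be diagonalised by an arbitrarily small perturbation from any Banach ideal not contained in the trace class. Bercovici and Voiculescu \cite{BV} showed that for commuting self-adjoint $n$-tuples the threshold is the Lorentz ideal $\Lc_{n,1}$. Ber, Sukochev, Zanin and Zhao \cite{BSZZ} carried this result over to $\sigma$-finite semifinite von Neumann algebras.

The last two results rest on the following invariant, due to Voiculescu \cite{V79}. Let $\F$ be the set of positive finite rank contractions on $H$.

\begin{definition}
The \emph{quasicentral modulus} of a tuple $\alpha=(\alpha(j))_{j=1}^n\in B(H)^n$ relative to a Banach ideal $\J$ is
$$k_{\J}(\alpha)=\sup_{a\in\F}\ \inf_{a\le r\in\F}\|[r,\alpha]\|_{\J},\qquad \|[r,\alpha]\|_{\J}=\max_{1\le j\le n}\|[r,\alpha(j)]\|_{\J}.$$
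\end{definition}

A commuting self-adjoint $n$-tuple is diagonal modulo arbitrarily small perturbations from $\J$ exactly when $k_\J(\alpha)=0$. If it has a non-zero absolutely continuous part, then by \cite{V79,BV}
\begin{equation}\label{BV}
k_\J(\alpha)=0\quad\Longleftrightarrow\quad \J\not\subset\Lc_{n,1}.
\end{equation}
The modulus is equally basic for noncommuting tuples, since its vanishing is the hypothesis of the noncommutative Weyl--von Neumann theorem modulo $\J$ in \cite{V79}. This leads to two questions. Which ideal replaces $\Lc_{n,1}$ for a general tuple? Which property of the tuple produces the obstruction?

Let $s_k(x)$ denote the singular values of $x$. The \emph{Macaev ideal} $\Lc_{\infty,1}$ consists of the operators with
$$\|x\|_{\infty,1}=\sum_{k\ge1}\frac{s_k(x)}{k}<\infty.$$
It contains every Schatten class $\Lc_p$, $p<\infty$. Voiculescu \cite{V90} showed that the Macaev modulus is always finite, and that ideals not contained in $\Lc_{\infty,1}$ give no obstruction at all. Positivity of the Macaev modulus is known for particular families of tuples. These include the Cuntz isometries \cite{V90}, the regular representation of a group carrying a finitely supported random walk of positive entropy \cite{V93}, and creation operators of subshifts \cite{Ok}. Our main result is an analogue of \eqref{BV} whose hypothesis concerns only the von Neumann algebra $W^*(\alpha)$ generated by $\alpha$ and $\one$.

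\begin{theorem}\label{main}
Let $\alpha\in B(H)^n$ be a self-adjoint $n$-tuple. Suppose $W^*(\alpha)$ is finite and not hyperfinite. For every Banach ideal $\J$,
$$k_\J(\alpha)=0\quad\Longleftrightarrow\quad\J\not\subset\Lc_{\infty,1}.$$
\end{theorem}

The new assertion is that $k_{\Lc_{\infty,1}}(\alpha)>0$. It applies, for instance, to \emph{every} finite generating set of a free group factor or of a ${\rm II}_1$ factor with property (T). For Schatten classes no restriction on the type is needed.

\begin{theorem}\label{schatten}
Let $\alpha\in B(H)^n$ be a self-adjoint $n$-tuple. If $k_{\Lc_p}(\alpha)<\infty$ for some $1\le p<\infty$, then $W^*(\alpha)$ is hyperfinite.
\end{theorem}

The two theorems have no common generalisation to the Macaev ideal and arbitrary type.

\begin{theorem}\label{example}
There is a self-adjoint $4$-tuple $\alpha$ such that $k_{\Lc_{\infty,1}}(\alpha)=0$ and $W^*(\alpha)$ is not hyperfinite.
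\end{theorem}

A hyperfinite algebra may have generators with positive Macaev modulus, as the Cuntz isometries show. The converse of our theorems therefore involves a choice of generators.

\begin{corollary}\label{char}
For a von Neumann algebra $\N\subset B(H)$ the following are equivalent:
\begin{enumerate}[\rm (i)]
\item $\N$ is hyperfinite;
\item $\N=W^*(\alpha)$ for a self-adjoint pair $\alpha$ with $k_{\Lc_1}(\alpha)=0$;
\item $\N=W^*(\alpha)$ for a self-adjoint tuple $\alpha$ with $k_{\Lc_p}(\alpha)<\infty$ for some $p<\infty$.
\end{enumerate}
If $\N$ is finite, these are also equivalent to
\begin{enumerate}[\rm (iv)]
\item $\N=W^*(\alpha)$ for a self-adjoint tuple $\alpha$ with $k_{\Lc_{\infty,1}}(\alpha)=0$.
\end{enumerate}
\end{corollary}

The closest earlier results derive amenability from growth. Connes \cite{C89} related finitely summable unbounded Fredholm modules to hyperfiniteness. Such a module makes some Schatten modulus finite \cite{V90}. Kirchberg and Vaillant \cite{KV} proved that a $C^*$-algebra with a filtration of subexponential growth is nuclear. Such a filtration makes the Macaev modulus vanish. Both hypotheses bound the ranks of the approximate units. The modulus controls only their commutators, and Theorem \ref{example} shows that this difference matters.

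To prove Theorem \ref{main}, we test $[r,\alpha]$ against operators from the dual ideal, as in \cite{V90} and \cite[Section 5]{BSZZ}. Following the group case \cite{V93}, we obtain these operators from a random walk of positive entropy. The relevant entropy is that of Alicki and Fannes \cite{AF}, and its relation to amenability is due to Das and Peterson \cite{DP}. For groups one can invoke almost everywhere convergence in the Shannon theorem and discard the atypical paths. Here the paths form a quantum spin chain, and the projections onto atypical paths of different lengths need not commute. The convergence in probability given by the quantum Shannon--McMillan theorem \cite{BKSS} does not control all lengths at once. Our main tool is a maximal inequality which does (Lemma \ref{maximal}).

Theorem \ref{main} is proved in Section \ref{sec finite}. Theorem \ref{schatten} and Corollary \ref{char} are proved in Section \ref{sec schatten}, and Theorem \ref{example} in Section \ref{sec example}. Section \ref{sec rem} states what remains open. Appendix \ref{app} contains a direct proof of the known half of Theorem \ref{main}.

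\section{Preliminaries}

All Hilbert spaces are separable, and inner products are linear in the first variable. We write $\theta_{\xi,\eta}$ for the operator $\zeta\mapsto\langle\zeta,\eta\rangle\xi$, so that $\Tr(x\theta_{\xi,\eta})=\langle x\xi,\eta\rangle$. The operator norm is $\|\cdot\|_\infty$, and $\|\cdot\|_p$ is the norm of $\Lc_p$. Norms of elements of tensor products are spatial.

\subsection{Quasicentral modulus}
We normalise Banach ideals so that $\|x\|_\infty\le\|x\|_\J$. By the closed graph theorem, an inclusion of Banach ideals is continuous.

\begin{fact}[{\cite[Proposition 1.1]{V79}}]\label{units}
If $r_k\in\F$ and $r_k\to\one$ strongly, then $k_\J(\alpha)\le\liminf_k\|[r_k,\alpha]\|_\J$. For a suitable sequence of this kind, $\|[r_k,\alpha]\|_\J\to k_\J(\alpha)$.
\end{fact}

The next lemma allows us to change the representation.

\begin{lemma}\label{transfer}
Let $\alpha$ be a self-adjoint tuple with $k_\J(\alpha)=0$, and let $\N=W^*(\alpha)$.
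\begin{enumerate}[\rm (i)]
\item If $\pi$ is a normal unital representation of $\N$, then $k_\J(\pi(\alpha))=0$.
\item Let $\mathcal A\subset\N\bar\otimes B(\ell_2)$ be the $*$-algebra of finite matrices whose entries are polynomials in $\alpha$. If $\pi$ is a normal unital representation of $\N\bar\otimes B(\ell_2)$, then $k_\J(\pi(\beta))=0$ for every finite tuple $\beta$ in $\mathcal A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $r_k\to\one$ with $\|[r_k,\alpha]\|_\J\to0$. Let $P_d$ be the projection onto the first $d$ coordinates of $\ell_2$.

(i) There is an isometry $v$ with $v\pi(x)=(x\otimes\one)v$ for all $x\in\N$. Put $r_k'=v^*(r_k\otimes P_{d_k})v$. Then $\|[r_k',\pi(\alpha)]\|_\J\le d_k\|[r_k,\alpha]\|_\J$. If $d_k\to\infty$ slowly enough, this tends to $0$, and $r_k'\to\one$ strongly.

(ii) For $i,j\le d$ we have $[r_k\otimes P_d,x\otimes e_{ij}]=[r_k,x]\otimes e_{ij}$. The Leibniz rule therefore gives $k_\J(\beta)=0$. The argument of (i), applied to $\N\bar\otimes B(\ell_2)$ and $\beta$, finishes the proof.
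\end{proof}

\subsection{Injective von Neumann algebras}
A von Neumann algebra $\N\subset B(H)$ is \emph{hyperfinite} if it is generated by an increasing sequence of finite dimensional $*$-subalgebras. It is \emph{injective} if it is the range of a projection of norm one defined on $B(H)$. The two properties are equivalent; see \cite{C76} and \cite[Chapter XVI]{T3}. We use the following results, in which $\bar x$ denotes the conjugate operator.

\begin{fact}\label{inj}
\begin{enumerate}[\rm (i)]
\item If $\N$ is injective, $x_i\in\N$ and $y_i\in\N'$, then $\|\sum_ix_iy_i\|_\infty\le\|\sum_ix_i\otimes y_i\|_\infty$; see \cite{EL} and \cite[Chapter XV]{T3}.
\item Let $\tau$ be a faithful normal tracial state on $\N$. Suppose a state $\varphi$ on $B(H)$ extends $\tau$ and satisfies $\varphi(xy)=\varphi(yx)$ for $x\in B(H)$, $y\in\N$. Then $\N$ is injective \cite{C76}.
\item If $\N$ is finite and not injective, there are a non-zero central projection $q$ and unitaries $v_1,\dots,v_m$ of $q\N$ with $\|\sum_iv_i\otimes\bar v_i\|_\infty<m$ \cite[Lemma 2.2]{H}.
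\item $\|\sum_ix_i\otimes y_i\|_\infty^2\le\|\sum_ix_i\otimes\bar x_i\|_\infty\|\sum_iy_i\otimes\bar y_i\|_\infty$ for all operators $x_i,y_i$ \cite[Lemma 2.4]{H}.
\end{enumerate}
\end{fact}

\subsection{Entropy}
For a density matrix $\rho$ and a positive matrix $\sigma$ whose support contains that of $\rho$, put
$$S(\rho)=-\Tr(\rho\log\rho),\qquad D(\rho\|\sigma)=\Tr\big(\rho(\log\rho-\log\sigma)\big).$$
The relative entropy $D$ does not increase when the same partial trace is applied to both arguments. If $\Tr\sigma=1$, it satisfies Pinsker's inequality $D(\rho\|\sigma)\ge\frac12\|\rho-\sigma\|_1^2$. Both facts can be found in \cite{OP}.

\section{A maximal inequality for quantum spin chains}

Let $K=\mathbb C^m$. A sequence of density matrices $\rho_N$ on $K^{\otimes N}$, $N\ge0$, with $\rho_0=1$, is called \emph{stationary} if both the partial trace of $\rho_N$ over the first factor and the partial trace over the last factor equal $\rho_{N-1}$.

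For a classical stationary process of entropy $h>0$, the probability of the first $l$ symbols is $O(e^{-hl/2})$, for all $l$ simultaneously, on a set of positive measure. The lemma below is a quantum form of this statement. As in the proof of the maximal ergodic theorem, we compare a quantity with its shift.

\begin{lemma}\label{maximal}
Let $(\rho_N)$ be stationary, and suppose $h=\inf_{N\ge1}\big(S(\rho_N)-S(\rho_{N-1})\big)>0$. Define operators on $K^{\otimes N}$ by
$$R_N=\sum_{l=0}^Ne^{hl/2}\,\rho_l\otimes\one^{\otimes(N-l)}.$$
Then $R_N\ge\one$, and
$$\Tr(\rho_NR_N^{-1})\ge\frac{h^2}{16m},\qquad N\ge1.$$
\end{lemma}
\begin{proof}
The term with $l=0$ is $\one$, so $R_N\ge\one$. Put $\kappa=h/(4m)$. Since $h\le S(\rho_1)\le\log m$, we have $0<\kappa<1$. Let $\sigma=R_N-\one+\kappa\one$, and let $\Tr_1$ be the partial trace over the first factor. By stationarity,
$$\Tr_1\sigma=e^{h/2}R_{N-1}+\tfrac h4\one\le e^{3h/4}R_{N-1}.$$
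The inequality $D(\rho_N\|\sigma)\ge D(\rho_{N-1}\|\Tr_1\sigma)$ therefore gives
$$\Tr(\rho_{N-1}\log R_{N-1})-\Tr(\rho_N\log\sigma)\ge S(\rho_N)-S(\rho_{N-1})-\tfrac{3h}4\ge\tfrac h4.$$
Next we use the partial trace over the last factor. Since $R_{N-1}\otimes\one\le R_N$ and the logarithm is operator monotone,
$$\Tr(\rho_{N-1}\log R_{N-1})=\Tr\big(\rho_N\log(R_{N-1}\otimes\one)\big)\le\Tr(\rho_N\log R_N).$$
Hence $\Tr\big(\rho_N(\log R_N-\log\sigma)\big)\ge h/4$. For $t\ge1$ we have
$$\log t-\log(t-1+\kappa)\le\frac{1}{t-1+\kappa}\le\frac1{\kappa t}.$$
Thus $\log R_N-\log\sigma\le\kappa^{-1}R_N^{-1}$, and the assertion follows.
\end{proof}

\section{Kuroda's theorem for tuples generating a finite von Neumann algebra}\label{sec finite}

Let $a_1,\dots,a_m\in B(H)$ and let $\xi\in H$ be a unit vector. Assume that
\begin{equation}\label{stat}
\sum_{s=1}^ma_s^*a_s=\one,\qquad\sum_{s=1}^m\langle xa_s\xi,a_s\xi\rangle=\langle x\xi,\xi\rangle
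\end{equation}
for all $x$ in the unital $*$-algebra generated by $a_1,\dots,a_m$. Define finite rank density matrices and their entropy rate by
\begin{equation}\label{walk}
z_0=\theta_{\xi,\xi},\qquad z_{N}=\sum_{s=1}^ma_sz_{N-1}a_s^*,\qquad h=\inf_{N\ge1}\big(S(z_N)-S(z_{N-1})\big).
\end{equation}
The following theorem is the main step towards Theorem \ref{main}. It is a noncommutative version of the result of \cite{V93}.

\begin{theorem}\label{entropy}
Assume \eqref{stat} and $h>0$. For every finite rank operator $r$,
$$\frac{h^2}{16m}\le\|r\xi-\xi\|+\Big(2+\frac{12}h\Big)\sum_{s=1}^m\|[r,a_s]\|_{\infty,1}.$$
In particular, $k_{\Lc_{\infty,1}}(a_1,\dots,a_m)>0$.
\end{theorem}

Its proof uses the following elementary estimate.

\begin{lemma}\label{macaev}
Let $h>0$. Suppose $\|Z_l\|_1\le1$ and $\|Z_l\|_2\le e^{-hl/4}$ for $0\le l<N$. For every $x\in\Lc_{\infty,1}$,
$$\sum_{0\le l<N}|\Tr(xZ_l)|\le\Big(2+\frac{12}h\Big)\|x\|_{\infty,1}.$$
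\end{lemma}
\begin{proof}
Put $\mu(t)=s_{\lfloor t\rfloor+1}(x)$. For $t\ge1$, the Schmidt expansion gives $x=x'+x''$ with $\|x'\|_2\le t^{1/2}\|x\|_\infty$ and $\|x''\|_\infty\le\mu(t)$. Taking $t=e^{hl/4}$, we obtain
$$|\Tr(xZ_l)|\le e^{-hl/8}\|x\|_\infty+\mu(e^{hl/4}).$$
It remains to note that $\sum_{l\ge0}e^{-hl/8}\le1+8/h$ and
\[\sum_{l\ge0}\mu(e^{hl/4})\le\mu(1)+\frac4h\int_1^\infty\mu(t)\frac{dt}t\le\Big(1+\frac4h\Big)\|x\|_{\infty,1}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
{\bf Step 1: the spin chain.} For a word $w=(s_1,\dots,s_l)$, put $a_w=a_{s_l}\cdots a_{s_1}$ and $e_w=e_{s_1}\otimes\dots\otimes e_{s_l}\in K^{\otimes l}$, where $(e_s)$ is the standard basis of $K=\mathbb C^m$. By \eqref{stat}, the map
$$V_l:H\to K^{\otimes l}\otimes H,\qquad V_l\eta=\sum_{|w|=l}e_w\otimes a_w\eta,$$
is an isometry. Writing $\one_l$ for the identity of $K^{\otimes l}$, we have $V_{l+l'}=(\one_l\otimes V_{l'})V_l$.

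Let $\Xi_l=V_l\xi$. The reduced density matrix of this unit vector on $H$ is $z_l$. Its reduced density matrix $\rho_l$ on $K^{\otimes l}$ is given by
\begin{equation}\label{gram}
\langle\rho_le_{w'},e_w\rangle=\langle a_w\xi,a_{w'}\xi\rangle .
\end{equation}
The two reduced density matrices have the same non-zero eigenvalues, so $S(\rho_l)=S(z_l)$. The first identity in \eqref{stat} shows that tracing out the last factor of $\rho_l$ gives $\rho_{l-1}$. The second identity, with $x=a_{w'}^*a_w$, shows the same for the first factor. Thus Lemma \ref{maximal} applies.

{\bf Step 2: the test vector.} Fix $N\ge1$ and set $\Psi=(R_N^{-1}\otimes\one)\Xi_N$. Then
$$\gamma:=\langle\Xi_N,\Psi\rangle=\langle(R_N\otimes\one)\Psi,\Psi\rangle=\Tr(\rho_NR_N^{-1})\in\Big[\frac{h^2}{16m},1\Big].$$
Every summand of $R_N$ is positive. Therefore
\begin{equation}\label{decay}
\|\Psi\|\le1,\qquad\langle(\rho_l\otimes\one)\Psi,\Psi\rangle\le e^{-hl/2},\quad 0\le l\le N.
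\end{equation}

Let $W:H\to K^{\otimes(N-l)}\otimes H$ be an isometry. We claim that there is an operator $Z$ with $\|Z\|_1\le1$ and $\|Z\|_2\le e^{-hl/4}$ such that
\begin{equation}\label{claim}
\langle(\one_l\otimes Wx)\Xi_l,\Psi\rangle=\Tr(xZ),\qquad x\in B(H).
\end{equation}
Indeed, write $\Phi=(\one_l\otimes W^*)\Psi=\sum_we_w\otimes\Phi_w$ and take $Z=\sum_w\theta_{a_w\xi,\Phi_w}$. Then \eqref{claim} holds, and $\|Z\|_1\le\|\Xi_l\|\|\Phi\|\le1$. By \eqref{gram} and \eqref{decay},
\begin{align*}
\|Z\|_2^2&=\sum_{w,w'}\langle a_w\xi,a_{w'}\xi\rangle\langle\Phi_{w'},\Phi_w\rangle=\langle(\rho_l\otimes\one)\Phi,\Phi\rangle\\
&=\langle(\rho_l\otimes WW^*)\Psi,\Psi\rangle\le e^{-hl/2}.
\end{align*}

{\bf Step 3: telescoping.} Put
$$\phi_l=\langle(\one_l\otimes V_{N-l}\,r)\Xi_l,\Psi\rangle,\qquad0\le l\le N.$$
Clearly $|\phi_0-\gamma|\le\|r\xi-\xi\|$. By Step 2, $|\phi_N|\le e^{-hN/4}\|r\|_2$.

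For $l<N$, consider the isometries $W_{l,s}\eta=e_s\otimes V_{N-l-1}\eta$. We have
$$V_{N-l}\,r=\sum_sW_{l,s}a_sr,\qquad(\one_1\otimes V_{N-l-1}\,r)V_1=\sum_sW_{l,s}ra_s.$$
Since $\Xi_{l+1}=(\one_l\otimes V_1)\Xi_l$, it follows that
$$\phi_{l+1}-\phi_l=\sum_s\langle(\one_l\otimes W_{l,s}[r,a_s])\Xi_l,\Psi\rangle=\sum_s\Tr([r,a_s]Z_{l,s}),$$
where $Z_{l,s}$ is the operator attached to $W_{l,s}$ in Step 2. Summing over $l$ and using Lemma \ref{macaev}, we obtain
$$\frac{h^2}{16m}\le\|r\xi-\xi\|+e^{-hN/4}\|r\|_2+\Big(2+\frac{12}h\Big)\sum_s\|[r,a_s]\|_{\infty,1}.$$
Letting $N\to\infty$ proves the inequality. The last assertion follows from Fact \ref{units}.
\end{proof}

The next lemma is essentially contained in \cite{DP}. We include the short proof.

\begin{lemma}\label{positive}
Let $\N$ be a von Neumann algebra with a faithful normal tracial state $\tau$, acting on $H=L_2(\N,\tau)$ with trace vector $\xi$. Suppose $\N$ is generated by unitaries $u_1=\one,u_2,\dots,u_m$, and put $a_s=m^{-1/2}u_s$. Then \eqref{stat} holds. If $\N$ is not injective, then $h>0$.
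\end{lemma}
\begin{proof}
The trace property gives \eqref{stat}. It also gives $\Tr(z_Nx)=\tau(x)$ for $x\in\N$. By Pinsker's inequality,
$$S(z_{N+1})-S(z_N)=\frac1m\sum_sD(u_sz_Nu_s^*\|z_{N+1})\ge\frac1{2m}\sum_s\|u_sz_Nu_s^*-z_{N+1}\|_1^2.$$
In particular $h\ge0$. Suppose $h=0$. Since $u_1=\one$, we can choose indices $N_k$ such that $\|u_sz_{N_k}u_s^*-z_{N_k}\|_1\to0$ for all $s$. Let $\varphi$ be a weak$^*$ cluster point of the states $\Tr(z_{N_k}\,\cdot\,)$ on $B(H)$. Then $\varphi|_\N=\tau$, and the set
$$\{y\in\N:\ \varphi(xy)=\varphi(yx)\text{ for all }x\in B(H)\}$$
is a $*$-algebra containing every $u_s$. By the Cauchy--Schwarz inequality, $|\varphi(xy)|$ and $|\varphi(yx)|$ are at most $\|x\|_\infty\tau(y^*y)^{1/2}$. So this set is closed in $\N$ for the $L_2$-norm, and hence equals $\N$. By Fact \ref{inj}(ii), $\N$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
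If $\J\not\subset\Lc_{\infty,1}$, then $k_\J(\alpha)=0$ by Proposition \ref{easy}.

Now let $\J\subset\Lc_{\infty,1}$, and suppose that $k_\J(\alpha)=0$. The inclusion is continuous, so $k_{\Lc_{\infty,1}}(\alpha)=0$. The finite algebra $\N=W^*(\alpha)$ has a faithful normal tracial state $\tau$. By Lemma \ref{transfer}(i), we may assume $H=L_2(\N,\tau)$.

Choose $t>0$ with $t\|\alpha(j)\|_\infty<\pi$ for all $j$. The unitaries $u_1=\one$ and $u_{j+1}=e^{it\alpha(j)}$, $1\le j\le n$, generate $\N$. By Duhamel's formula,
$$\|[r,u_{j+1}]\|_{\infty,1}\le t\|[r,\alpha(j)]\|_{\infty,1},\qquad r\in\F.$$
Hence $k_{\Lc_{\infty,1}}(u_1,\dots,u_{n+1})=0$. This contradicts Lemma \ref{positive} and Theorem \ref{entropy}.
\end{proof}

\section{Schatten classes and von Neumann algebras of arbitrary type}\label{sec schatten}

In an arbitrary von Neumann algebra, a vector satisfying \eqref{stat} need not be available. We instead compare the powers of an operator $\sum_sa_sy_s$ with those of $\sum_sa_s\otimes y_s$. Such a comparison is the idea behind \cite{KV}.

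\begin{proposition}\label{powers}
Let $1<p<\infty$. Let $a_1,\dots,a_m$ and $y_1,\dots,y_m$ be contractions on $H$ such that every $a_s$ commutes with every $y_{s'}$. Suppose $T=\frac1m\sum_sa_sy_s$ is self-adjoint, and put $\widetilde T=\frac1m\sum_sa_s\otimes y_s$. If $k_{\Lc_p}(a_1,\dots,a_m)=0$, then $T\le\|\widetilde T\|_\infty^{1/p}\one$.
\end{proposition}
\begin{proof}
Let $\sigma=\|\widetilde T\|_\infty^{1/p}$. For $x\in\Lc_p$ define $\Theta_0(x)=x$ and
$$\Theta_N(x)=m^{-N}\sum_{s_1,\dots,s_N}a_{s_1}\cdots a_{s_N}\,x\,y_{s_1}\cdots y_{s_N}.$$

{\bf Step 1:} We show that $\|\Theta_N(x)\|_\infty\le\sigma^N\|x\|_p$.

Fix unit vectors $\xi,\eta$. Then $\langle\Theta_N(x)\xi,\eta\rangle=\Tr(xZ)$, where $Z$ is the average of the rank one contractions
$$\theta_{y_{s_1}\cdots y_{s_N}\xi,\ (a_{s_1}\cdots a_{s_N})^*\eta}.$$
Thus $\|Z\|_1\le1$. Moreover, $\langle Z\zeta,\zeta'\rangle=\langle\widetilde T^N(\zeta\otimes\xi),\eta\otimes\zeta'\rangle$, so $\|Z\|_\infty\le\sigma^{pN}$. For the conjugate exponent $p'$ we get $\|Z\|_{p'}\le\|Z\|_1^{1/p'}\|Z\|_\infty^{1/p}\le\sigma^N$. H\"older's inequality proves the claim.

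{\bf Step 2:} Let $r\in\F$. Moving the factor $a_{s_{l+1}}$ across $r$ gives
$$\Theta_{l+1}(r)=\Theta_l(r)T+C_l,\qquad C_l=\frac1m\sum_s\Theta_l([a_s,r])y_s.$$
By induction,
$$rT^N=\Theta_N(r)-\sum_{l=0}^{N-1}C_lT^{N-1-l}.$$
Let $\lambda>\sigma$, and let $e$ be the spectral projection of $T$ for $[\lambda,\infty)$. Multiply on the right by $T^{-N}e$, apply Step 1, and let $N\to\infty$. This yields
$$\|re\|_\infty\le\sum_{l\ge0}\sigma^l\lambda^{-l-1}\max_s\|[r,a_s]\|_p=\frac{\max_s\|[r,a_s]\|_p}{\lambda-\sigma}.$$
By Fact \ref{units}, $e=0$.
\end{proof}

The following lemma supplies the operators $y_s$. It combines Fact \ref{inj}(iii) with the continuous decomposition.

\begin{lemma}\label{gap}
Let $\N$ be a non-injective von Neumann algebra. Represent $\N_1=\N\bar\otimes B(\ell_2)$ in standard form, with modular conjugation $J$. There are contractions $v_1,\dots,v_m\in\N_1$ and unit vectors $\xi_k$ such that
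$$\Big\|\frac1m\sum_sv_s\otimes\bar v_s\Big\|_\infty<1,\qquad\lim_{k\to\infty}\|v_sJv_sJ\xi_k-\xi_k\|=0,\quad1\le s\le m.$$
\end{lemma}
\begin{proof}
Identify $\ell_2$ with $L_2(\mathbb R)$. Let $\mathcal C\subset\N_1$ be the crossed product of $\N$ by a modular automorphism group. The algebra $\mathcal C$ is semifinite, it is the fixed point algebra of an action of $\mathbb R$ on $\N_1$, and $\N$ is the fixed point algebra of the dual action on $\mathcal C$; see \cite[Chapters X and XII]{T2}. Averaging with an invariant mean gives conditional expectations $\mathcal E:\N_1\to\mathcal C$ and $\mathcal C\to\N$, not necessarily normal. The second one shows that $\mathcal C$ is not injective.

Choose finite projections $e_k\uparrow\one$ in $\mathcal C$. Some corner $e_k\mathcal Ce_k$ is not injective. Otherwise, let $\mathcal E_k$ be norm one projections onto these corners; a point-weak$^*$ cluster point of the maps $x\mapsto\mathcal E_k(e_kxe_k)$ would be a norm one projection onto $\mathcal C$. By Fact \ref{inj}(iii), there are a non-zero finite projection $q\in\mathcal C$ and unitaries $v_1,\dots,v_m$ of $q\mathcal Cq$ satisfying the first inequality.

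Let $\tau$ be a tracial state on $q\mathcal Cq$. The state $\tau\circ\mathcal E$ on $q\N_1q$ is invariant under conjugation by each $v_s$. Approximate it in the weak$^*$ topology by normal states, and pass to convex combinations. This gives normal states $\varphi_k$ on $\N_1$ with $\varphi_k(q)=1$ and $\|\varphi_k(v_s^*\cdot v_s)-\varphi_k\|\to0$ for all $s$.

Let $\xi_k$ be the vector of the natural cone representing $\varphi_k$. The vector $v_sJv_sJ\xi_k$ also lies in the cone, and it represents $\varphi_k(v_s^*\cdot v_s)$. By the Araki--Powers--St{\o}rmer inequality \cite[Theorem IX.1.2]{T2},
\[\|v_sJv_sJ\xi_k-\xi_k\|^2\le\|\varphi_k(v_s^*\cdot v_s)-\varphi_k\|\to0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{schatten}]
Increasing $p$, we may assume $p>1$. Take $r_k\to\one$ with $\sup_k\|[r_k,\alpha]\|_p<\infty$. The commutators tend to $0$ in the weak operator topology, and hence weakly in the reflexive space $\Lc_p^n$. Passing to convex combinations, we obtain $k_{\Lc_p}(\alpha)=0$.

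Suppose $\N=W^*(\alpha)$ is not injective. Take $v_s$ and $\xi_k$ from Lemma \ref{gap}, and put $y_s=Jv_sJ\in\N_1'$. Then
$$\beta:=\Big\|\frac1m\sum_sy_s\otimes\bar y_s\Big\|_\infty=\Big\|\frac1m\sum_sv_s\otimes\bar v_s\Big\|_\infty<1.$$
Let $a_1,\dots,a_m$ be contractions in the algebra $\mathcal A\subset\N_1$ of Lemma \ref{transfer}(ii). By that lemma, the tuple $(a_s,a_s^*)_{s=1}^m$ has zero $\Lc_p$-modulus in the standard representation. By Fact \ref{inj}(iv),
$$\Big\|\frac1{2m}\sum_s(a_s\otimes y_s+a_s^*\otimes y_s^*)\Big\|_\infty\le\beta^{1/2}.$$
Proposition \ref{powers}, applied to $\frac1{2m}\sum_s(a_sy_s+a_s^*y_s^*)$, now gives
$$\frac1m\sum_s{\rm Re}\,\langle a_sy_s\xi_k,\xi_k\rangle\le\beta^{1/(2p)}.$$
The right-hand side does not depend on the $a_s$. By the Kaplansky density theorem, the inequality also holds with $v_s$ in place of $a_s$. Letting $k\to\infty$, we get $1\le\beta^{1/(2p)}$, a contradiction.
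\end{proof}

\begin{proof}[Proof of Corollary \ref{char}]
Condition (ii) implies (iii) and (iv). Theorem \ref{schatten} shows that (iii) implies (i). If $\N$ is finite, Theorem \ref{main} shows that (iv) implies (i).

Assume (i). Let $A_1\subset A_2\subset\cdots$ be finite dimensional unital $*$-subalgebras generating $\N$, and let $A$ be the norm closure of their union. Fix a dense sequence $(x_i)$ in $\bigcup_lA_l$ and an orthonormal basis $(\xi_i)$ of $H$. Let $U_k$ be the set of self-adjoint pairs $\alpha$ in $A$ with the following two properties:
\begin{enumerate}[\rm (a)]
\item each of $x_1,\dots,x_k$ is at distance less than $1/k$ from a polynomial in $\alpha$;
\item some finite rank projection $r$ fixes $\xi_1,\dots,\xi_k$ and satisfies $\|[r,\alpha]\|_1<1/k$.
\end{enumerate}
The set $U_k$ is open in norm. For large $l$ it contains every pair generating $A_l$: take for $r$ the projection onto $A_l\xi_1+\dots+A_l\xi_k$. Generating pairs are dense among the self-adjoint pairs of a finite dimensional $C^*$-algebra, so $U_k$ is dense. By Baire's theorem there is $\alpha\in\bigcap_kU_k$, and it satisfies (ii).
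\end{proof}

\section{The Macaev ideal and infinite von Neumann algebras}\label{sec example}

In this section we prove Theorem \ref{example}. The operators are the generators of a free group, compressed to a random subtree of its Cayley graph. A small proportion of the edges are closed, but a closed edge stops a path only many steps later. The open edges make the algebra non-injective. The long delays allow an approximate unit to vary slowly.

\subsection{The construction}
Let $G$ be the free group on $s_1,s_2$, with identity $o$ and word length $|\cdot|$. Consider the tree with vertex set $G$ and edges $\{g,s_jg\}$. The group acts on this tree by right translations, freely on the edges. We choose the following data successively for $\nu=1,2,\dots$.
\begin{enumerate}[\rm (a)]
\item Put $\e_\nu=2^{-\nu}/10$. Choose $p_\nu\in(0,1)$ and then an integer $L_\nu\ge\nu$ with
$$2\sqrt{p_\nu}+(1-p_\nu\e_\nu)^{L_\nu}\le1/\nu.$$
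\item Using residual finiteness, choose a normal subgroup $\Gamma_\nu$ of finite index such that the edges of the ball $\{|g|\le L_\nu\}$ lie in distinct $\Gamma_\nu$-orbits. Let $\Omega_\nu$ be the finite probability space of $\Gamma_\nu$-invariant sets of edges, each orbit being included independently with probability $\e_\nu$.
\item Choose an integer $d_\nu>L_\nu$, with $d_\nu\ge d_{\nu-1}+L_{\nu-1}$ if $\nu>1$, such that
$$1+\log\big(4\cdot3^{d_\nu+L_\nu}|\Omega_1|\cdots|\Omega_\nu|\big)\le2(d_\nu-L_\nu).$$
This is possible because $\log3<2$.
\end{enumerate}
Let $\Omega=\prod_\nu\Omega_\nu$ with the product measure. This measure is invariant under the right translations $\omega\mapsto\omega t$, $t\in G$.

We say that $\omega_\nu\in\Omega_\nu$ \emph{separates $g$ from $x$} if the geodesic from $x$ to $g$ contains an edge of $\omega_\nu$ which is followed on it by at least $d_\nu$ further edges. On $H=L_2(\Omega\times G)$, let $q_\nu$ be multiplication by the indicator of
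$$\{(\omega,g):\ \omega_\nu\text{ does not separate }g\text{ from }o\},$$
and let $q=\prod_\nu q_\nu$. Define unitary representations of $G$ by
$$(\lambda_tf)(\omega,g)=f(\omega,t^{-1}g),\qquad(U_tf)(\omega,g)=f(\omega t,gt).$$
They commute with each other. Put $b_j=q\lambda_{s_j}q$ for $j=1,2$. Let $\alpha$ consist of the real and imaginary parts of $b_1$ and $b_2$.

\begin{lemma}\label{noninj}
The algebra $W^*(\alpha)$ is not injective.
\end{lemma}
\begin{proof}
Let $\chi_j(\omega)$ be the indicator of the event that the edge $\{o,s_j\}$ belongs to no $\omega_\nu$. This event has probability at least $9/10$. Put $y_j=\chi_jU_{s_j}^*$.

The projection $U_{s_j}^*qU_{s_j}$ is defined like $q$, with $s_j$ in place of $o$. The geodesics from $o$ and from $s_j$ to any vertex differ only by the edge $\{o,s_j\}$. Hence $\chi_jU_{s_j}^*qU_{s_j}=\chi_jq$, that is, $y_jq=qy_j$. Since $y_j$ also commutes with every $\lambda_t$, we have $y_j\in W^*(\alpha)'$.

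Let $\xi=1\otimes\delta_o$. Then $b_j\xi=1\otimes\delta_{s_j}$ and $y_j\xi=\chi_j\otimes\delta_{s_j}$. Therefore
$$\sum_{j=1}^2\langle(b_j^*y_j+b_jy_j^*)\xi,\xi\rangle\ge4\cdot\frac9{10}>2\sqrt3.$$
On the other hand, $q$ and $\chi_j$ are multiplications by indicators, while $\lambda_t$ and $U_t$ preserve positivity of functions. By pointwise domination,
$$\Big\|\sum_{j=1}^2(b_j^*\otimes y_j+b_j\otimes y_j^*)\Big\|_\infty\le\Big\|\sum_{j=1}^2(\lambda_{s_j}^*\otimes U_{s_j}^*+\lambda_{s_j}\otimes U_{s_j})\Big\|_\infty=2\sqrt3.$$
The equality follows from Fell's absorption principle and Kesten's formula \cite{Ke}. Now apply Fact \ref{inj}(i).
\end{proof}

\subsection{The approximate unit}
Fix $\nu$, and write $p,\e,L,d$ for $p_\nu,\e_\nu,L_\nu,d_\nu$. Let $Y$ be the Markov operator on $L_2(\Omega_\nu)$ which resamples each orbit of edges independently with probability $p$. It is a tensor product of positive contractions, so $0\le Y\le\one$. Also $Y1=1$.

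Let $x$ be a vertex with $|x|=L$. For $1\le i\le L$, let $\Pi_i^x$ be the projection given by the event that the first edge of $\omega_\nu$ on the geodesic from $o$ to $x$ is the $i$-th edge of that geodesic. Let $\Pi^x_\infty=\one-\sum_{i=1}^L\Pi_i^x$, and put
$$Y^x=\sum_{i=1}^L\Pi_i^xY\Pi_i^x.$$
The square root in the next proof arises as in the adversary bound for quantum search \cite{Am}.

\begin{lemma}\label{noise}
We have $\|Y-Y^x\|_\infty\le1/\nu$.
\end{lemma}
\begin{proof}
Write
$$Y-Y^x=\Pi_\infty^xY\Pi_\infty^x+B+B^*,\qquad B=\sum_{1\le i'<i\le\infty}\Pi_i^xY\Pi_{i'}^x,$$
where the indices range over $\{1,\dots,L,\infty\}$. All these operators have non-negative kernels. Clearly $B1\le1$. The function $B^*1$ is the conditional probability that resampling moves the first edge of $\omega_\nu$ on the geodesic further from $o$ or leaves no such edge. This requires that edge to be resampled, so $B^*1\le p$. By the Schur test, $\|B\|_\infty\le\sqrt p$.

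The $L$ edges of the geodesic lie in distinct orbits. Hence $\Pi^x_\infty Y\Pi^x_\infty1\le(1-p\e)^L$, and the Schur test gives $\|\Pi^x_\infty Y\Pi^x_\infty\|_\infty\le(1-p\e)^L$. The assertion follows from (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
By Lemma \ref{noninj} and Fact \ref{units}, it suffices to find $r_\nu\in\F$ such that $r_\nu\to\one$ strongly and $\|[r_\nu,b_j]\|_{\infty,1}\to0$.

{\bf Step 1: definition of $r_\nu$.} Let $A_g$ be the projection on $L_2(\Omega_\nu)$ given by the event that $\omega_\nu$ does not separate $g$ from $o$. Thus $A_g=\one$ for $|g|\le d$. For $|g|\ge L$, let $x=x(g)$ be the vertex of length $L$ on the geodesic from $o$ to $g$. If $d\le|g|\le d+L$, then $A_g=\sum_{i>|g|-d}\Pi_i^x$, including $i=\infty$. If $|g|\ge d+L$, then $A_g\le\Pi^x_\infty$. In both cases $A_g$ commutes with $Y^x$, and in the second case $Y^xA_g=0$. Define positive contractions
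$$Y_g=\begin{cases}Y,&|g|\le L,\\[2pt]\dfrac{d-|g|}{d-L}\,Y+\dfrac{|g|-L}{d-L}\,Y^{x(g)},&L\le|g|\le d,\\[8pt]Y^{x(g)}A_g,&|g|\ge d.\end{cases}$$
Let $P$ be the projection onto the constants in $L_2(\prod_{\nu'>\nu}\Omega_{\nu'})$. Let $r_\nu$ act on the fibre $L_2(\Omega)\otimes\delta_g$ as $\one\otimes Y_g\otimes P$, where the first factor corresponds to $\Omega_1\times\dots\times\Omega_{\nu-1}$.

Since $Y_g=0$ for $|g|\ge d+L$, we have $r_\nu\in\F$ and
\begin{equation}\label{rank}
\rank r_\nu\le2\cdot3^{d+L}|\Omega_1|\cdots|\Omega_\nu|.
\end{equation}
If $f$ depends only on $\omega_1,\dots,\omega_{\nu-1}$ and $|g|\le\nu$, then $r_\nu$ fixes $f\otimes\delta_g$. Hence $r_\nu\to\one$ strongly.

{\bf Step 2: the commutators.} The operator $r_\nu$ commutes with $q_{\nu'}$ for $\nu'<\nu$, because it acts trivially on the corresponding factor. It commutes with $q_{\nu'}$ for $\nu'>\nu$, because by (c) such a $q_{\nu'}$ is the identity on the fibres with $|g|\le d+L$. Therefore
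$$\|[r_\nu,b_j]\|_\infty\le\|[r_\nu,q_\nu\lambda_{s_j}q_\nu]\|_\infty.$$
The last commutator maps the fibre over $g$ into the fibre over $s_jg$. Let $g,g'$ be adjacent vertices with $|g'|=|g|+1$. Then $A_{g'}\le A_g$. Up to a sign and an adjoint, the block of the commutator corresponding to this edge is either zero or
$$\one\otimes(Y_{g'}A_{g'}-A_{g'}Y_g)\otimes P.$$
If $|g|\ge d$, both terms in the bracket equal $Y^{x(g)}A_{g'}$. If $|g|<d$, the bracket is $Y_{g'}-Y_g$, and Lemma \ref{noise} bounds its norm by $1/(\nu(d-L))$. Thus
$$\|[r_\nu,b_j]\|_\infty\le\frac1{\nu(d-L)}.$$
An operator $z$ of rank at most $M$ satisfies $\|z\|_{\infty,1}\le(1+\log M)\|z\|_\infty$. The commutator has rank at most $2\rank r_\nu$. By \eqref{rank} and (c), $\|[r_\nu,b_j]\|_{\infty,1}\le2/\nu$.
\end{proof}

\section{Final remarks}\label{sec rem}

Call a tuple \emph{block diagonal} if it is a direct sum of tuples of finite matrices. Such a tuple commutes with a sequence of finite rank projections increasing to $\one$. Finite rank operators are dense in $\Lc_{\infty,1}$, so every Macaev perturbation of a block diagonal tuple has zero Macaev modulus. By Lemma \ref{transfer}(i), the same holds for its direct summands. Theorem \ref{main} thus has the following consequence. \emph{A self-adjoint tuple generating a non-hyperfinite finite von Neumann algebra is never a direct summand of a self-adjoint Macaev perturbation of a block diagonal tuple.} By Theorem \ref{schatten}, for Schatten class perturbations this is true without finiteness.

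Two questions remain open. First, consider the Banach ideals $\J$ for which $k_\J(\alpha)=0$ forces $W^*(\alpha)$ to be hyperfinite. Among tuples generating finite algebras, Theorem \ref{main} identifies them as the ideals contained in $\Lc_{\infty,1}$. Among all tuples, we have shown that they include every ideal contained in a Schatten class, and that they exclude $\Lc_{\infty,1}$. We do not determine the exact boundary.

Second, let $\mathcal M$ be a semifinite von Neumann algebra and $\alpha\in\mathcal M^n$, and define the modulus through the trace of $\mathcal M$, as in \cite{BSZZ}. The natural substitute for injectivity is then the existence of a conditional expectation from $\mathcal M$ onto $W^*(\alpha)$. We do not know whether Theorem \ref{main} holds in this form. The obstacle is that the spin chain in the proof of Theorem \ref{entropy} is no longer stationary.

\appendix
\section{Ideals not contained in the Macaev ideal}\label{app}

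The following result is due to Voiculescu \cite{V90}. We give a direct proof, so that Theorem \ref{main} is self-contained.

\begin{proposition}\label{easy}
If $\J\not\subset\Lc_{\infty,1}$, then $k_\J(\alpha)=0$ for every self-adjoint $n$-tuple $\alpha\in B(H)^n$.
\end{proposition}
\begin{proof}
We may assume $\|\alpha(j)\|_\infty\le1$. Fix a projection $e$ of finite rank $d\ge1$. Let $p_l$ be the projection onto the span of the subspaces $w(\alpha)eH$, where $w$ runs over the words of length at most $l$. Then $\rank p_l\le N_l:=d(n+1)^l$. Put $q_0=p_0$ and $q_l=p_l-p_{l-1}$ for $l\ge1$. Since $\alpha(j)p_lH\subset p_{l+1}H$, we have
$$[p_l,\alpha(j)]=q_l\alpha(j)q_{l+1}-q_{l+1}\alpha(j)q_l.$$

Let $M>1+\log d$. There is a finite rank operator $x$ with $\|x\|_\J=1$ and $\|x\|_{\infty,1}\ge M$; otherwise truncation would give $\J\subset\Lc_{\infty,1}$. Put $c_l=s_{N_l}(x)$ and $c=\sum_{l\ge0}c_l$. Grouping the singular values into the blocks $N_l<k\le N_{l+1}$, we get
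$$M\le1+\log d+c\log(n+1).$$
The operator $r=c^{-1}\sum_lc_lp_l$ belongs to $\F$, and $r\ge e$. For $y=\sum_lc_lq_{l+1}\alpha(j)q_l$ we have $y^*y\le\sum_lc_l^2q_l$. The singular values of $\sum_lc_lq_l$ are dominated by those of $x$, so $\|y\|_\J\le1$. Since $[r,\alpha(j)]=c^{-1}(y^*-y)$, it follows that
$$\|[r,\alpha]\|_\J\le\frac2c\le\frac{2\log(n+1)}{M-1-\log d}.$$
As $M$ and $e$ are arbitrary, $k_\J(\alpha)=0$.
\end{proof}

\end{document}
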